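\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[The logarithm in two problems of Erd\H{o}s]{The logarithm in two problems of Erd\H{o}s\\ on lacunary sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n_{j+1}\ge(1+\eps)n_j$. Peres and Schlag proved that the graph on $\Z$ with distances $n_j$ has chromatic number $O(\eps^{-1}\log(1/\eps))$, and that some $\theta$ satisfies $\inf_j\|n_j\theta\|\gg\eps/\log(1/\eps)$. They left open whether the logarithms are needed. We show that neither bound is sharp. The chromatic number is at most $\eps^{-1}2^{O(\log^*(1/\eps))}$, where $\log^*$ is the iterated logarithm; this nearly matches the lower bound $\eps^{-1}$. The Diophantine bound improves to $\eps/\sqrt{\log(1/\eps)}$. In contrast, under the weaker hypothesis $n_{j+M}>2n_j$ used in their proof, we show that their Diophantine bound $1/(M\log M)$ has exactly the right order.
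\end{abstract}

\maketitle

\section{Introduction}

Throughout, $0<\eps\le1/4$, logarithms are to base $2$, and $\|x\|$ is the distance from $x$ to $\Z$. Implied constants are absolute. A set $S=\{n_1<n_2<\cdots\}$ of positive integers is \emph{$\eps$-lacunary} if $n_{j+1}\ge(1+\eps)n_j$ for all $j$. Let $\chi(S)$ be the chromatic number of the graph on $\Z$ in which $x,y$ are adjacent when $|x-y|\in S$, and let
\[
\delta(S)=\sup_{\theta\in\R}\ \inf_{n\in S}\|n\theta\|.
\]
Two problems of Erd\H{o}s (see \cite{Er,Ka,PS}), in their quantitative form, ask how large $\chi(S)$ and how small $\delta(S)$ can be for $\eps$-lacunary $S$. A sequence beginning with $1,2,\dots,\lfloor1/\eps\rfloor$ has $\chi(S)>1/\eps$ and $\delta(S)<\eps$.

\subsection*{Previous results}
De Mathan \cite{dM} and Pollington \cite{Po} proved $\delta(S)\gg\eps^4/\log(1/\eps)$. Katznelson \cite{Ka} observed that $\chi(S)\ll1/\delta(S)$ and proved $\delta(S)\gg\eps^2/\log(1/\eps)$. Akhunzhanov and Moshchevitin \cite{AM} obtained $\delta(S)\gg\eps^2$. Peres and Schlag \cite{PS} then proved
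\begin{equation}\label{PS1}
\chi(S)\ll\frac{\log(1/\eps)}{\eps},\qquad \delta(S)\gg\frac{\eps}{\log(1/\eps)}.
\end{equation}
They deduced \eqref{PS1} from the following statement \cite[Theorem 3.1]{PS}: for $M\ge4$,
\begin{equation}\label{PS2}
n_{j+M}>2n_j\ \text{ for all } j\qquad\Longrightarrow\qquad\delta(S)\ge\frac1{240\,M\log M}.
\end{equation}
To my knowledge the orders of magnitude in \eqref{PS1} and \eqref{PS2} have not been improved since, and none of the logarithms was known to be necessary. See \cite[\S7.3]{Survey} for a recent survey and \cite{YGKB} for a recent appearance of \eqref{PS2}.

\subsection*{New results}
Let $\log^*x$ be the number of times the logarithm must be applied to $x$ to obtain a number at most $1$.

\begin{theorem}\label{thmA}
There is an absolute constant $C$ such that every $\eps$-lacunary $S$ satisfies
\[
\chi(S)\le\frac{C^{\log^*(1/\eps)}}{\eps}.
\]
\end{theorem}

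The factor $C^{\log^*x}$ grows more slowly than $\log\log\cdots\log x$ with any fixed number of logarithms. Theorem~\ref{thmA} determines the answer to Erd\H{o}s's colouring problem up to this factor.

\begin{theorem}\label{thmB}
There is an absolute constant $c>0$ such that every $\eps$-lacunary $S$ satisfies
\[
\delta(S)\ge\frac{c\,\eps}{\sqrt{\log(1/\eps)}}.
\]
\end{theorem}

Neither theorem could have been obtained by sharpening \eqref{PS2}, because \eqref{PS2} is already optimal.

\begin{theorem}\label{thmC}
For every sufficiently large $M$ there is a set $S=\{n_1<n_2<\cdots\}$ of positive integers with $n_{j+M}>2n_j$ for all $j$ and
\[
\delta(S)\ll\frac1{M\log M}.
\]
\end{theorem}

So the two usual ways of measuring lacunarity, by consecutive ratios and by the number of terms in $[x,2x]$, lead to different orders of magnitude.

We prove Theorem~\ref{thmB} in a form that allows shifts and a varying $\eps$ (Theorem~\ref{thmB2}). This has the following consequence.

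\begin{corollary}\label{cor}
For every nonconstant $f\in\Z[x]$ there is a real $\theta$ with
\[
\liminf_{n\to\infty}\ n\sqrt{\log n}\,\|f(n)\theta\|>0.
\]
\end{corollary}

Moshchevitin \cite{Mo} proved this with $n\log n$ in place of $n\sqrt{\log n}$, answering a question of Schmidt about $f(n)=n^2$. Theorem~\ref{thmB} also shows that, for large $N$, the lonely runner bound $\delta(\{v_1,\dots,v_N\})\ge1/(N+1)$ holds whenever $v_{j+1}/v_j\ge1+C\sqrt{\log N}/N$. Dubickas \cite{Du} needed $1+C(\log N)/N$.

We do not decide whether $\chi(S)\ll1/\eps$ or $\delta(S)\gg\eps$ holds for all $\eps$-lacunary $S$. We also do not know whether $\chi(S)$ can be as large as $M\log M$ under the hypothesis of \eqref{PS2}.

\subsection*{Method}
Suppose $S$ has $M$ terms in each dyadic block. The bad event attached to a block depends on about $\log M$ earlier blocks, so the local lemma argument of \cite{PS} needs its probability to be $O(1/\log M)$.

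For Theorem~\ref{thmA} we do not ask one rotation to separate all the edges. We ask a rotation of $\T^3$ to leave only about $(\log M)^4$ distances per block, still well spread out. A second moment estimate makes failure unlikely enough for the local lemma, and the step wastes only a constant factor in the number of colours. We then iterate.

For Theorem~\ref{thmB} we show that the forbidden arcs are nearly uniformly distributed at a scale only $2^{O(\sqrt{\log M})}$ times their length. In effect this shortens the range of dependence to $O(\sqrt{\log M})$ blocks. The arithmetic input is a bound of Bondarenko and Seip for GCD sums, whose use in variance estimates is classical.

For Theorem~\ref{thmC} we start from a small unavoidable set of binary words. It gives a covering by shifted arcs, and we remove the shifts by a compactness argument.

\section{Two lemmas}

Write $\T=\R/\Z$, $e(x)=e^{2\pi ix}$, and $\|x\|=\max_i\|x_i\|$ for $x\in\T^d$. We use $|\cdot|$ both for Lebesgue measure and for cardinality. The $k$th \emph{block} is $[2^{k-1},2^k)$, and $S_k=S\cap[2^{k-1},2^k)$ for $k\ge1$.

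For an integer $s\ge1$, a subset of $\T^d$ has \emph{level $s$} if it is a union of half-open dyadic cubes of side $2^{-s}$. For $s\le0$ the sets of level $s$ are $\emptyset$ and $\T^d$. Let $P_s$ be the Fourier multiplier on $\T^d$ with symbol
\[
\prod_{i=1}^d\max\bigl(0,\,1-2^{1-s}|\xi_i|\bigr),\qquad \xi\in\Z^d.
\]

\begin{lemma}\label{smooth}
Let $f\ge0$ be continuous on $\T^d$. Then $P_sf\ge0$, and $\int_Xf\le5^d\int_XP_sf$ for every set $X$ of level $s$.
\end{lemma}

\begin{proof}
If $s\le0$ then $P_sf=\int f$ and the claim is clear. Let $s\ge1$ and $A=2^{s-1}$. The operator $P_s$ is convolution over $\R^d$ with $\prod_iA\bigl(\frac{\sin\pi Ay_i}{\pi Ay_i}\bigr)^2$. Each factor is nonnegative, and is at least $4A/\pi^2\ge2^s/5$ when $|y_i|\le2^{-s}$. So on each dyadic cube of side $2^{-s}$, the function $P_sf$ is at least $5^{-d}$ times the average of $f$ over that cube.
\end{proof}

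The \emph{height} of a positive rational $b/a$ in lowest terms is $\max(a,b)$. Height is submultiplicative, and
\begin{equation}\label{height}
|\log\rho|\ge1/H\quad\text{if $\rho\ne1$ has height at most $H$.}
\end{equation}

Fix an integer $D\ge2$ and real shifts $\gamma_n$. Define the dilated Fej\'er kernels
\[
\phi_n(\theta)=\sum_{|a|<D}\Bigl(1-\frac{|a|}D\Bigr)e\bigl(a(n\theta-\gamma_n)\bigr).
\]
They satisfy
\begin{equation}\label{fejer}
\phi_n\ge0,\qquad \phi_n(\theta)\ge D/3\ \text{ if }\ \|n\theta-\gamma_n\|\le1/(2D).
\end{equation}
Let $T$ be an integer with $2^T\ge4D^2$. An ordered pair $(n,m)$ of integers in the $k$th block, possibly equal, is \emph{$T$-resonant} if
\begin{equation}\label{res}
|an-bm|<2^{k-T-1}\quad\text{for some integers }1\le a,b<D.
\end{equation}

\begin{lemma}\label{pairs}
If \eqref{res} holds, then
\begin{equation}\label{reslog}
|\log(n/m)-\log(b/a)|<2^{1-T},
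\end{equation}
and the fraction $b/a$ is determined by $(n,m)$. Denote its height by $h(n,m)$. For all $n,m$ in the $k$th block we have $P_{k-T}\phi_n=1$ and
\[
P_{k-T}(\phi_n\phi_m)\ \begin{cases}=1&\text{if $(n,m)$ is not $T$-resonant},\\ \le3D/h(n,m)&\text{if $(n,m)$ is $T$-resonant}.\end{cases}
\]
\end{lemma}

\begin{proof}
Since $an,bm\ge2^{k-1}$, \eqref{res} implies \eqref{reslog}. The quotient of two admissible fractions has height at most $D^2$, and its logarithm is less than $2^{2-T}\le D^{-2}$ in absolute value. By \eqref{height} the two fractions are equal.

The operator $P_{k-T}$ removes all frequencies of absolute value at least $2^{k-T-1}$, so $P_{k-T}\phi_n=1$. The product $\phi_n\phi_m$ is a sum of terms of frequency $an-bm$, where $|a|,|b|<D$, with coefficients of modulus at most $1$. The term $a=b=0$ equals $1$. Any other term can survive only if $ab>0$ and $(|a|,|b|)$ satisfies \eqref{res}. In that case all surviving $(a,b)$ are integer multiples of one coprime pair with maximum $h=h(n,m)$. There are at most $1+2D/h\le3D/h$ of them.
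\end{proof}

\section{The chromatic number: proof of Theorem \ref{thmA}}

Let $R$ be a power of two. An \emph{$R$-cell} is a set $\{n\in\N: i/R\le\log n<(i+1)/R\}$ with $i\in\Z$. The integers in each block are partitioned into $R$ such cells. Call $S\subset\N$ \emph{$R$-regular} if
\begin{itemize}
\item[(i)] every $R$-cell contains at most $R^3$ elements of $S$;
\item[(ii)] $|\log(n/m)|\ge R^{-12}$ whenever $n,m$ are distinct elements of $S$ in the same block.
\end{itemize}
In particular, such a set has $|S_k|\le R^4$ for all $k$.

\begin{proposition}\label{sieve}
There is an absolute constant $R_0\ge16$ with the following property. Let $R\ge R_0$ and $r$ be powers of two with $\log R\le r<2\log R$, and put $D=\lceil(54R^4/r^4)^{1/3}\rceil$. If $S$ is $R$-regular, then there is $\theta\in\T^3$ such that
\[
S(\theta)=\{n\in S:\|n\theta\|<1/(4D)\}
\]
is $r$-regular.
\end{proposition}

\begin{proof}
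Put
\[
p=27/D^3,\qquad T=13\log R,\qquad \ell=\lceil\log(4D)\rceil,\qquad K=T+\ell.
\]
Then $pR^4\le r^4/2$. If $R_0$ is large, we also have $r^{12}\le R$, $2^T\ge4D^2$ and $K\le15\log R$.

Let $U_k$ be the set of $\theta$ for which $S(\theta)$ violates $r$-regularity within the $k$th block. It is open, because a violation persists when elements are added. Let $B_k$ be the union of the dyadic cubes of side $2^{-k-\ell}$ that meet $U_k$. We shall find a trigonometric polynomial $G_k$ with
\begin{equation}\label{major}
G_k\ge1_{B_k},\qquad P_{k-T}G_k\ll r^{-2}.
\end{equation}

\emph{Correlations.} Fix $k$ and write $P=P_{k-T}$. Take all $\gamma_n=0$ and put $\Phi_n(\theta)=\phi_n(\theta_1)\phi_n(\theta_2)\phi_n(\theta_3)$. Set $h(n,m)=\infty$ for pairs that are not $T$-resonant. Lemma~\ref{pairs}, applied in each coordinate, gives
\begin{equation}\label{corr}
P\Phi_n=1,\qquad P(\Phi_n\Phi_m)\le1+\frac{729}{p\,h(n,m)^3}\qquad(n,m\in S_k).
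\end{equation}
Fix $n\in S_k$. If $m,m'\in S_k$ resonate with $n$ through the same fraction, then $|\log(m/m')|<2^{2-T}\le R^{-12}$ by \eqref{reslog}, so $m=m'$. There are at most $2h$ fractions of height $h$. Hence, for $H\ge1$,
\begin{equation}\label{tail}
\sum_{m\in S_k:\ h(n,m)\ge H}h(n,m)^{-3}\le\sum_{h\ge H}\frac2{h^2}\le\frac4H.
\end{equation}
The convergence of this series is the reason for working in three dimensions.

\emph{Crowded cells.} Let $Q$ be the intersection of $S$ with one of the $r$-cells of the $k$th block. Then $|Q|\le R^4/r$, so $p|Q|\le r^3/2$. Put $F_Q=p\sum_{n\in Q}\Phi_n$. By \eqref{corr} and \eqref{tail},
\begin{equation}\label{var}
P\bigl((F_Q-p|Q|)^2\bigr)=p^2\sum_{n,m\in Q}\bigl(P(\Phi_n\Phi_m)-1\bigr)\ll p|Q|\ll r^3.
\end{equation}

\emph{Close pairs.} Call $(n,m)\in S_k^2$ \emph{close} if $0<|\log(n/m)|<r^{-12}$. For a given $n$, the possible $m$ lie in at most $2Rr^{-12}+2\le4Rr^{-12}$ of the $R$-cells. So there are at most $4R^4r^{-12}$ of them.

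Suppose a close pair is resonant. Then $b/a\ne1$, by (ii) and \eqref{reslog}. Also $|\log(b/a)|\le2r^{-12}$, so $h(n,m)\ge r^{12}/2$ by \eqref{height}. Therefore the function $W=p^2\sum_{(n,m)\text{ close}}\Phi_n\Phi_m$ satisfies
\begin{equation}\label{close}
PW\ll R^4\bigl(p^2R^4r^{-12}+p\,r^{-12}\bigr)\ll r^{-4}.
\end{equation}

\emph{The majorant.} Define
\[
G_k=W+4r^{-6}\sum_Q(F_Q-p|Q|)^2,
\]
where the sum is over the $r$ cells of the block. By \eqref{var} and \eqref{close}, $PG_k\ll r^{-2}$. Clearly $G_k\ge0$.

Let $\theta\in B_k$, and choose $\theta'\in U_k$ in the same dyadic cube. Every $n\in S_k\cap S(\theta')$ has $\|n\theta\|\le1/(4D)+2^{-\ell}\le1/(2D)$, so $p\Phi_n(\theta)\ge1$ by \eqref{fejer}. If $S(\theta')$ contains a close pair, then $W(\theta)\ge1$. Otherwise it contains more than $r^3$ elements of some $Q$, and then $F_Q(\theta)-p|Q|\ge r^3/2$. In both cases $G_k(\theta)\ge1$. This proves \eqref{major}.

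\emph{The local lemma.} We finish with the one-sided local lemma argument of \cite{PS}. Put $X_k=\T^3\setminus(B_1\cup\dots\cup B_k)$, with $X_k=\T^3$ for $k\le0$. The set $X_{k-K}$ has level $k-T$. By Lemma~\ref{smooth} and \eqref{major}, $|B_k\cap X_{k-K}|\ll r^{-2}|X_{k-K}|$. Since $K\le15r$, for large $R_0$ this gives
\[
|B_k\cap X_{k-K}|\le\frac1{4K}|X_{k-K}|.
\]
We claim that $|X_k|\ge(1-\frac1{2K})|X_{k-1}|$ for all $k$. This is trivial for $k\le0$. If it holds for all smaller indices, then
\[
|X_{k-1}|\ge\Bigl(1-\frac1{2K}\Bigr)^K|X_{k-K}|\ge\frac12|X_{k-K}|.
\]
Hence $|B_k\cap X_{k-1}|\le\frac1{2K}|X_{k-1}|$, which proves the claim.

Thus no finite subfamily of the open sets $U_k$ covers $\T^3$. By compactness, some $\theta$ lies in none of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $g(R)$ be the supremum of $\chi(S)/R^4$ over all $R$-regular sets $S$. If $R<R_0$, every such set satisfies the hypothesis of \eqref{PS2} with $M=\lceil2R_0^4\rceil$. Since $\chi(S)\ll1/\delta(S)$, we get $g(R)\le C_0$ for an absolute constant $C_0$.

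Let $R\ge R_0$ and let $S$ be $R$-regular. Take $r,D,\theta$ from Proposition~\ref{sieve}. Following Katznelson, partition $\T^3$ into $(4D)^3$ half-open cubes of side $1/(4D)$, and colour $x\in\Z$ by the cube containing $x\theta$. If $x,y$ get the same colour and $|x-y|\in S$, then $|x-y|\in S(\theta)$. Taking the product with a proper colouring for $S(\theta)$ gives
\[
\chi(S)\le(4D)^3\chi(S(\theta))\le C_1(R/r)^4\chi(S(\theta)),\qquad C_1=64\cdot432.
\]
So $g(R)\le C_1g(r)$. Since $r/4<\frac12\log R\le\log(R/4)$, we have $\log^*(r/4)\le\log^*(R/4)-1$. By induction,
\[
g(R)\le C_0C_1^{\log^*(R/4)}.
\]

Finally let $S$ be $\eps$-lacunary. The numbers $\log n$, $n\in S$, are $\eps$-separated, because $\log(1+\eps)\ge\eps$. Let $R$ be the least power of two with $R^4\ge2/\eps$, so that $R\ge2$ and $R^4<32/\eps$. An $R$-cell contains at most $1+1/(R\eps)\le R^3$ elements of $S$, and $\eps\ge R^{-12}$. So $S$ is $R$-regular. As $R/4\le1/\eps$, we conclude that $\chi(S)\le32C_0C_1^{\log^*(1/\eps)}/\eps$.
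\end{proof}

\section{Diophantine approximation: proof of Theorem \ref{thmB}}

\begin{theorem}\label{thmB2}
There is an absolute constant $c>0$ with the following property. Let $1\le L_1\le L_2\le\cdots$ be real numbers with $L_k/k$ nonincreasing. Let $S\subset\N$ satisfy $|\log(n/m)|\ge2^{-L_k}$ for all $k$ and all distinct $n,m\in S_k$. Then for any real numbers $\gamma_n$ there is $\theta\in\T$ such that
\[
\|n\theta-\gamma_n\|\ge\frac{c\,2^{-L_k}}{\sqrt{L_k}}\qquad\text{for all $k$ and all $n\in S_k$.}
\]
\end{theorem}

Theorem~\ref{thmB} is the case $L_k=\log(1/\eps)$, $\gamma_n=0$.

For Corollary~\ref{cor}, we may assume that $f$ has degree $d$ and positive leading coefficient. For $n\ge n_0$ the values $f(n)$ are positive and $\log(f(n+1)/f(n))\ge1/(2n)$. If $f(n)$ lies in the $k$th block, then $n$ is within a factor depending only on $f$ of $2^{k/d}$. Apply Theorem~\ref{thmB2} to $S=\{f(n):n\ge n_0\}$ with $L_k=k/d+C_f$, for a suitable constant $C_f$.

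\subsection{Counting approximate rational ratios}
Bondarenko and Seip \cite[Theorem 1]{BS} proved that there is an absolute constant $A$ such that, for large $N$ and distinct positive integers $u_1,\dots,u_N$,
\[
\sum_{i,j=1}^N\frac{\gcd(u_i,u_j)}{\sqrt{u_iu_j}}\ll N\exp\Biggl(A\sqrt{\frac{\log N\,\log\log\log N}{\log\log N}}\Biggr).
\]
The exponent is $o(\sqrt{\log N})$. So, for all sufficiently large $L$,
\begin{equation}\label{gcd}
\sum_{i,j=1}^N\frac{\gcd(u_i,u_j)}{\sqrt{u_iu_j}}\le2^{\sqrt L}N\qquad\text{whenever }1\le N\le2^L.
\end{equation}
We need a version for ratios that are only close to rationals.

\begin{lemma}\label{count}
Let $L$ be sufficiently large and $M=2^L$. Let $V$ be a set of at most $M$ positive numbers whose logarithms are $1/M$-separated. Let $1\le H\le M$ and let $r\ge1$ be an integer. Then the number of pairs $(n,m)\in V^2$ such that
\begin{equation}\label{adj}
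|\log(n/m)-\log\rho|\le M^{-10r}\quad\text{for some rational $\rho$ of height at most $H$}
\end{equation}
is at most $2\cdot2^{\sqrt L}MH(M/H)^{1/r}$.
\end{lemma}

\begin{proof}
Write the number of pairs as $\Delta M$. We may assume $\Delta>2H$. Condition \eqref{adj} defines a graph on $V$, in which each vertex counts as one of its own neighbours. Repeatedly delete vertices with fewer than $\Delta/2$ remaining neighbours. Each deletion removes fewer than $\Delta$ ordered pairs, so the process stops at a nonempty subgraph of minimum degree at least $\Delta/2$.

Fix a vertex $n_0$ of this subgraph, and let $V_i$ be the ball of radius $i$ about $n_0$ in the subgraph. Since $|V_1|\ge H$ and $|V_{r+1}|\le M$, there is $1\le i\le r$ with
\[
|V_{i+1}|\le(M/H)^{1/r}|V_i|.
\]

Put $\tau=M^{-10r}$. For each $n\in V_{i+1}$, multiplying the fractions along a path to $n_0$ gives a rational $\rho_n$ of height at most $M^{r+1}$ with $|\log(n/n_0)-\log\rho_n|\le(r+1)\tau$. The $\rho_n$ are distinct, because $2(r+1)\tau<1/M$.

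Suppose $n,m\in V_{i+1}$ satisfy \eqref{adj}. Then $\rho_n/(\rho_m\rho)$ has height at most $M^{2r+3}$, and its logarithm is at most $(2r+3)\tau<M^{-(2r+3)}$ in absolute value. By \eqref{height}, $\rho_n/\rho_m=\rho$ exactly.

Multiply the $\rho_n$ by a common denominator to get distinct positive integers $u_n$. Adjacent $n,m\in V_{i+1}$ then satisfy $\gcd(u_n,u_m)/\sqrt{u_nu_m}\ge1/H$. There are at least $|V_i|\Delta/2$ such ordered pairs. By \eqref{gcd},
\[
\frac{|V_i|\Delta}{2H}\le2^{\sqrt L}|V_{i+1}|\le2^{\sqrt L}(M/H)^{1/r}|V_i|.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thmB2}}
Adding a large absolute constant to every $L_k$ preserves the hypotheses and affects only the value of $c$. So we may assume that all $L_k$ are sufficiently large and that $|S_k|\le2^{L_k}$. Put
\[
\lambda_k=\frac1{200\sqrt{L_k}},\qquad \delta_k=\frac{10^{-5}\,2^{-L_k}}{\sqrt{L_k}},\qquad s_k=k+\lceil\log(1/\delta_k)\rceil.
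\]
Then $s_k-k$ is nondecreasing and at most $2L_k$.

For $n\in S_k$, call the components of the open set $\{\theta\in\T:\|n\theta-\gamma_n\|<\delta_k\}$ the \emph{arcs of $n$}. Let $B_k$ be the union of the dyadic intervals of length $2^{-s_k}$ that meet an arc of some $n\in S_k$. Put $X_k=\T\setminus(B_1\cup\dots\cup B_k)$, with $X_k=\T$ for $k\le0$. We prove by induction that
\begin{equation}\label{ind}
|X_k|\ge e^{-\lambda_k}|X_{k-1}|\qquad(k\ge1).
\end{equation}
It follows that no finite family of arcs covers $\T$, and compactness gives the theorem.

Fix $k$ and assume \eqref{ind} for all smaller indices. Write $L=L_k$, $M=2^L$, $\lambda=\lambda_k$, $\delta=\delta_k$ and $X=X_{k-1}$.

\medskip\noindent\emph{Step 1: coarse sets containing $X$.}
For an integer $s<s_k$ put $Y_s=X_{k-(s_k-s)}$. This set has level $s$, because $s_{k-i}\le s_k-i$ for $0\le i<k$. It contains $X$, and it grows as $s$ decreases.

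For $j\le k$ we have $L_j\ge jL/k$, so $\lambda_j\le\lambda\sqrt{k/j}$. Hence, for $0\le u<k$,
\[
\sum_{j=u+1}^k\lambda_j\le2\lambda\sqrt k\,(\sqrt k-\sqrt u)\le2\lambda(k-u).
\]
The induction hypothesis therefore gives
\begin{equation}\label{Y}
|Y_s|\le e^{2\lambda(s_k-s)}|X|.
\end{equation}
For integers $r\ge2$ put $T_r=\lceil11rL\rceil$ and $Z_r=Y_{k-T_r}$. Since $s_k-k+T_r\le13rL$, we have
\begin{equation}\label{Z}
X\subset Z_2\subset Z_r,\qquad|Z_r|\le e^{0.13\,r\sqrt L}|X|\le2^{r\sqrt L/4}|X|.
\end{equation}

\medskip\noindent\emph{Step 2: the arcs rarely cluster on $X$.}
Let $D=2^{\lfloor L-20\sqrt L\rfloor}$ and $F=\sum_{n\in S_k}\phi_n$. We claim that
\begin{equation}\label{cluster}
|X\cap\{F>2M\}|\le2^{-\sqrt L}|X|.
\end{equation}
Put $g_{n,m}=P_{k-T_2}(\phi_n\phi_m)\ge0$. Since $2^{T_2}\ge4D^2$, Lemmas~\ref{smooth} and~\ref{pairs} give
\begin{equation}\label{V}
\int_{Z_2}(F-|S_k|)^2\le5\sum_{n,m\in S_k}\int_{Z_2}(g_{n,m}-1)\le5\sum_{(n,m)\ T_2\text{-resonant}}\ \int_{Z_2}g_{n,m}.
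\end{equation}
Split the last sum into the classes $H/2<h(n,m)\le H$, where $H\le D$ is a power of two. Fix one class, and put
\[
j=\log(M/H)\ge20\sqrt L,\qquad r=\lceil j/\sqrt L\rceil.
\]
By \eqref{reslog}, every pair in the class satisfies \eqref{adj} with $2$ in place of $r$. If a pair is also $T_r$-resonant, then it is so through the same fraction, by the uniqueness in Lemma~\ref{pairs}. It then satisfies \eqref{adj} with $r$ itself.

\emph{Pairs that are $T_r$-resonant.} Since $(M/H)^{1/r}\le2^{\sqrt L}$, Lemma~\ref{count} shows that there are at most $2\cdot2^{2\sqrt L}MH$ of these. Each has $g_{n,m}\le6D/H$. By \eqref{Z}, their integrals sum to at most
\[
12\cdot2^{2\sqrt L}MD\,|Z_2|\le12\cdot2^{-17\sqrt L}M^2|X|.
\]

\emph{Pairs that are not $T_r$-resonant.} By Lemma~\ref{count} with $2$ in place of $r$, there are at most $2\cdot2^{\sqrt L}M^22^{-j/2}$ of these. Fourier multipliers commute, so Lemma~\ref{pairs} gives $P_{k-T_r}g_{n,m}=1$ for each of them. By Lemma~\ref{smooth} and \eqref{Z},
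\[
\int_{Z_2}g_{n,m}\le\int_{Z_r}g_{n,m}\le5|Z_r|\le5\cdot2^{(j+\sqrt L)/4}|X|.
\]
So their integrals sum to at most
\[
10\cdot2^{(5\sqrt L-j)/4}M^2|X|\le10\cdot2^{-3\sqrt L}M^2|X|.
\]

There are at most $L+1$ classes. Hence, for large $L$, the left side of \eqref{V} is at most
\[
110(L+1)2^{-3\sqrt L}M^2|X|\le2^{-\sqrt L}M^2|X|.
\]
Since $|S_k|\le M$ and $X\subset Z_2$, Chebyshev's inequality gives \eqref{cluster}.

\medskip\noindent\emph{Step 3: removing the arcs.}
Put $s=k+\log(4D)$. For large $L$ we have $1\le s_k-s\le21\sqrt L$, so $|Y_s|\le e^{0.21}|X|$ by \eqref{Y}. Call a dyadic interval $I$ of length $2^{-s}=2^{-k}/(4D)$ \emph{good} if it contains a point $\theta$ with $F(\theta)\le2M$.

Let $I$ be good and let $\theta$ be such a point. If an arc of $n\in S_k$ meets $I$, then $\|n\theta-\gamma_n\|\le\delta+1/(4D)\le1/(2D)$, so $\phi_n(\theta)\ge D/3$. This can happen for at most $6M/D$ values of $n$. For each of them only one arc meets $I$, since the gaps between the arcs of $n$ are longer than $I$.

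The dyadic intervals of length $2^{-s_k}$ that meet a given arc have total length at most
\[
2\delta/n+2\cdot2^{-s_k}\le6\delta2^{-k}=24\delta D|I|.
\]
Therefore $|B_k\cap I|\le144M\delta|I|$.

Every point of $X$ lies in a good interval contained in $Y_s$, or else satisfies $F>2M$. Using \eqref{cluster},
\[
|B_k\cap X|\le144M\delta|Y_s|+2^{-\sqrt L}|X|\le\bigl(200M\delta+2^{-\sqrt L}\bigr)|X|\le\frac\lambda2|X|,
\]
because $200M\delta=0.4\lambda$ and $L$ is large. Since $1-\lambda/2\ge e^{-\lambda}$, this proves \eqref{ind}. \qed

\section{A matching construction: proof of Theorem \ref{thmC}}

A set of binary words is \emph{unavoidable} if every infinite binary sequence contains one of them. Mykkeltveit \cite{My} showed that there are unavoidable sets of $O(2^\ell/\ell)$ words of length $\ell$. We include a short proof of the version we need. It uses the random minimizer idea of Schleimer, Wilkerson and Aiken \cite{SWA}.

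\begin{lemma}\label{words}
Let $w\ge10$ be an integer and $Q=2^{2w-1}$. There is a set $U\subset\{0,\dots,Q-1\}$ with $|U|\le3Q/w$ and the following property. For every $\alpha\in\T$ there are $0\le i<w$ and $u\in U$ with $\|2^i\alpha-u/Q\|\le1/Q$.
\end{lemma}

\begin{proof}
Identify $\{0,\dots,Q-1\}$ with the binary words of length $2w-1$. Each such word has $w$ subwords of length $w$, counted by position. Choose a uniformly random linear order on $\{0,1\}^w$. Put a word in $U$ if its least subword occurs in the first or the last position.

A word whose $w$ subwords are distinct lies in $U$ with probability $2/w$. The subwords in two given positions agree for exactly a proportion $2^{-w}$ of all words, even if the positions overlap. Hence the expectation of $|U|/Q$ is at most $2/w+\binom w22^{-w}\le3/w$. Fix an order with $|U|\le3Q/w$.

In a binary expansion of $\alpha$, consider the subwords of length $w$ in positions $0,\dots,2w-2$. Let $p$ be a position of the least one. Put $i=p$ if $p<w$, and $i=p-w+1$ otherwise. The word $u$ of length $2w-1$ in position $i$ then belongs to $U$. It is the initial word of a binary expansion of $2^i\alpha$ modulo $1$, so $\|2^i\alpha-u/Q\|\le1/Q$.
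\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $w$ be the largest integer with $6\cdot2^{2w-1}/w\le M$, and let $Q=2^{2w-1}$. By maximality, $24Q>M(w+1)$. For large $M$ it follows that $w\ge10$, $w\gg\log M$ and $Q\gg M\log M$. Take $U$ from Lemma~\ref{words}.

We first imitate the shifts $u/Q$ by multiples of $\theta$ itself. The set
\[
E=\{\theta\in\T:\|Q!\,\theta\|\ge1/Q\}
\]
is compact and contains no rational with denominator at most $Q$. So for each $\theta\in E$ and each $u\in U$ there is a positive integer $h$ with $\|h\theta+u/Q\|<1/Q$. These inequalities persist in a neighbourhood of $\theta$. By compactness there are sets $E_1,\dots,E_N$ covering $E$, and positive integers $h_{\nu,u}$, such that
\[
\|h_{\nu,u}\theta+u/Q\|<1/Q\qquad(\theta\in E_\nu,\ u\in U).
\]

We now give each $E_\nu$ its own run of $w$ dyadic scales. Let $t$ be ten times the largest of $Q!$ and all the $h_{\nu,u}$. Define
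\[
S=\{Q!\}\cup\bigl\{2^{\nu w+i}t+h_{\nu,u}:\ 1\le\nu\le N,\ 0\le i<w,\ u\in U\bigr\}.
\]
Apart from $Q!$, the elements of $S$ lie in the intervals $[2^mt,\,2^mt+t/10]$ with $m\ge w$, and each of these intervals contains at most $|U|$ of them. An interval $[x,2x]$ meets at most two of these intervals, and meets none if it contains $Q!$. So $[x,2x]$ contains at most $2|U|\le M$ elements of $S$. This says that $n_{j+M}>2n_j$ in the increasing enumeration of $S$.

If $\theta\notin E$, then $\|Q!\,\theta\|<1/Q$. If $\theta\in E_\nu$, apply Lemma~\ref{words} to $\alpha=2^{\nu w}t\theta$. It gives $i$ and $u$ with
\[
\bigl\|(2^{\nu w+i}t+h_{\nu,u})\theta\bigr\|\le\|2^i\alpha-u/Q\|+\|h_{\nu,u}\theta+u/Q\|<2/Q.
\]
Hence $\delta(S)\le2/Q\ll1/(M\log M)$. The set $S$ is finite. To obtain an infinite sequence, keep appending three times the last term.
\end{proof}

\end{document}
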